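\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,bm}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Intervals in every projection]{Intervals in every projection of a self-similar set under Diophantine conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
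We prove that every orthogonal projection of a planar self-similar set $E$ contains an interval, provided that the rotation angles are simultaneously Diophantine with exponent $\tau$ and $\dim_HE>1+\tau$. Jin and Sahlsten had obtained positive length for $\dim_HE>1+2\tau$. Under the corresponding condition on the logarithms of the contraction ratios, every sum $uK+L$, $u\ne0$, of self-similar subsets of the line contains an interval when $\dim_HK+\dim_HL>1+\tau$. For three or more summands we reach the sharp threshold: under an explicit arithmetic condition, the sum contains an interval as soon as the dimensions add up to more than one. No separation is assumed and no parameter is perturbed. The proof rests on a Dolgopyat-type cancellation estimate for oscillating slabs, which makes the exceptional directions sparse, and on a multiscale construction of a sequence of renormalisations that avoids them.
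\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

By Marstrand's theorem \cite{Mar54}, a Borel set $E\subset\R^2$ with $\dim_HE>1$ projects to a set of positive length in almost every direction. The theorem identifies no good direction and says nothing about interior points. For self-similar sets one would like to know whether \emph{every} projection is large, and whether it contains an \emph{interval}. For products of two Cantor sets, whose projections are arithmetic sums, the second question goes back to Palis \cite{Pal87}.

Much is now known about the first question. With dense rotations, every projection has the expected dimension \cite{PS09,HS12}. This does not force absolute continuity of projected measures \cite{NPS12,Ra17}. Rapaport \cite{Ra20} proved positive length in all directions for homogeneous planar systems outside a non-explicit set of parameters. Jin and Sahlsten proved that all projections have positive measure for dense rotations in dimension at least three \cite{JS26a}, and under Diophantine and dimension conditions in the plane and for sums of two sets \cite{JS26b}. Nonlinear systems are treated in \cite{ARW26b}.

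Intervals have been harder to find. The thickness criteria of Newhouse \cite{New79} and Astels \cite{Ast00} depend on the sizes of the gaps and cannot be read off from the dimension. Moreira and Yoccoz \cite{MY01} reached the threshold $1$ for generic nonlinear Cantor sets. Takahashi \cite{Tak18} did so for self-similar sets after a perturbation that increases the number of maps. There are also results for random sets \cite{RS15}. The Fourier method gives intervals in typical projections to lines only when the dimension exceeds $2$ \cite{PS00}, and the smoothness results of \cite{ARW26a} for prescribed projections use a spectral gap, which commuting rotations do not have.

Here we obtain intervals in every direction for a given system, from its dimension and the arithmetic of its linear parts. Throughout, self-similar sets have more than one point, and no separation condition is imposed.

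\subsection{Planar self-similar sets}

Let $e_\theta=(\cos2\pi\theta,\sin2\pi\theta)$ and $\pi_\theta x=e_\theta\cdot x$ for $\theta\in\T=\R/\Z$. Let $O_\alpha$ be rotation by $2\pi\alpha$, and put $\|t\|_\T=\dist(t,\Z)$. As in \cite{JS26b}, a vector $(\alpha_1,\ldots,\alpha_m)$ satisfies $(D)_\tau$ if, for some $c>0$,
$$
 \max_j\|k\alpha_j\|_\T\ge ck^{-\tau}\qquad\text{for all integers }k\ge1.
$$

\begin{theorem}\label{thm:planar}
Let $E\subset\R^2$ be the attractor of the contractions $S_i(x)=r_iO_{\alpha_i}x+t_i$, $1\le i\le m$, where $(\alpha_1,\ldots,\alpha_m)$ satisfies $(D)_\tau$. If
$$
 \dim_HE>1+\tau,
$$
then there is $c>0$ such that $\pi_\theta E$ contains an interval of length $c$ for every $\theta\in\T$. Moreover, every $\pi_\theta E$ is the closure of its interior, and its boundary has Hausdorff dimension less than one.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(1)] Under the same arithmetic condition, \cite[Theorem 1.1]{JS26b} gives positive length when $\dim_HE>1+2\tau$, together with the dimension of almost every fibre. Theorems \ref{thm:planar} and \ref{thm:main} strengthen both conclusions under a weaker hypothesis.
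\item[(2)] The angles $\alpha_j=2^{j/(m+1)}$ satisfy $(D)_{1/m}$. With these angles the theorem applies to all contraction ratios and translations for which $\dim_HE>1+1/m$.
\item[(3)] We do not know whether $1+\tau$ can be replaced by $1$.
\end{itemize}
\end{remark}

If one of the maps reverses orientation, the same proof needs no Diophantine condition and gives the sharp threshold.

\begin{theorem}\label{thm:refl}
Let $E\subset\R^2$ be a self-similar set whose maps have orthogonal parts generating a dense subgroup of $\mathrm O(2)$. If $\dim_HE>1$, then the conclusions of Theorem \ref{thm:planar} hold.
\end{theorem}

\subsection{Sums of self-similar sets}

Let $d\ge2$. For $1\le i\le d$, let $K_i\subset\R$ be the attractor of finitely many maps $S_{ij}(x)=r_{ij}x+t_{ij}$ with $0<|r_{ij}|<1$, and put $\beta_{ij}=\log(1/|r_{ij}|)$. We write $|\cdot|$ for the supremum norm. We say that these systems satisfy $(D)''_\tau$ if, for some $c>0$,
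\begin{equation}\label{eq:dio-sum}
 \max_{i,j}\|t_i\beta_{ij}\|_\T\ge c|t|^{-\tau}
 \qquad\text{for all }t\in\R^d\text{ with }t_1+\cdots+t_d=0\text{ and }|t|\ge1.
\end{equation}
For $d=2$ this is exactly the joint condition $(D)'_\tau$ of \cite[Theorem 1.3]{JS26b}, where positive length is proved above the threshold $1+2\tau$.

\begin{theorem}\label{thm:two}
Suppose that the systems defining $K_1,K_2$ satisfy $(D)''_\tau$ and that $\dim_HK_1+\dim_HK_2>1+\tau$. Then $uK_1+K_2$ contains an interval for every $u\ne0$.
\end{theorem}

With a third summand, the loss $\tau$ disappears.

\begin{theorem}\label{thm:three}
Let $d\ge3$, and suppose that the systems defining $K_1,\ldots,K_d$ satisfy $(D)''_\tau$ for every $\tau>d-2$. If
$$
 \dim_HK_1+\cdots+\dim_HK_d>1,
$$
then $u_1K_1+\cdots+u_dK_d$ contains an interval for all nonzero $u_1,\ldots,u_d$.
\end{theorem}

The threshold is optimal, since the sum has zero length when the dimensions add up to less than one. The arithmetic condition can be secured by $d-1$ of the summands, and the last one is then arbitrary.

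\begin{corollary}\label{cor:ex}
\begin{itemize}
\item[(i)] For every $a\in(0,1)$ and $\eps>0$ there is an explicit self-similar set $K\subset\R$ of dimension $a$ such that $K+L$ contains an interval for every self-similar $L\subset\R$ with $\dim_HL>1-a+\eps$.
\item[(ii)] Suppose that $\beta_{12}/\beta_{11}$ and $\beta_{22}/\beta_{21}$ are algebraic irrationals. Then $K_1+K_2+L$ contains an interval for every self-similar $L\subset\R$ with $\dim_HK_1+\dim_HK_2+\dim_HL>1$.
\end{itemize}
\end{corollary}

\subsection{Fibres and nonlinear images}

We treat the two settings together. In case (I), $d=2$, $E$ is a planar self-similar set, and $\mathcal D=\R^2\setminus\{0\}$. In case (II), $E=K_1\times\cdots\times K_d$, and $\mathcal D$ is the set of vectors in $\R^d$ with no zero coordinate. Here $\dim_HE=\sum_i\dim_HK_i$. Write $\pi_vz=v\cdot z$ and $t_+=\max\{t,0\}$.

\begin{theorem}\label{thm:main}
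Let $E$ satisfy $(D)_\tau$ in case $(\mathrm I)$ or $(D)''_\tau$ in case $(\mathrm{II})$, and suppose that
\begin{equation}\label{eq:hyp}
 \dim_HE>1,\qquad (2-\dim_HE)_+<d-1-\tau.
\end{equation}
Alternatively, let $E$ be as in Theorem \ref{thm:refl}. Let $0<\eps<\dim_HE-1$.
\begin{itemize}
\item[(a)] For every compact $\mathcal V\subset\mathcal D$ there is $c>0$ such that, for each $v\in\mathcal V$,
\begin{equation}\label{eq:fibre}
 \dim_H\bigl(E\cap\pi_v^{-1}\{y\}\bigr)\ge\dim_HE-1-\eps
\end{equation}
for all $y$ in some interval of length $c$.
\item[(b)] If $F:\R^d\to\R$ is $C^1$ and $\nabla F(z)\in\mathcal D$ for some $z\in E$, then \eqref{eq:fibre} holds with $F$ in place of $\pi_v$ for all $y$ in some interval. In particular, $F(E)$ contains an interval.
\item[(c)] For every $v\in\mathcal D$, the set $\pi_vE$ is the closure of its interior. Its boundary, and the set of $y\in\pi_vE$ where \eqref{eq:fibre} fails, have Hausdorff dimension less than one. The fibre over almost every $y\in\pi_vE$ has dimension $\dim_HE-1$.
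\end{itemize}
\end{theorem}

For $d=2$, condition \eqref{eq:hyp} reads $\dim_HE>1+\tau$. For $d\ge3$ and $\dim_HE>1$, it holds for $\tau$ slightly larger than $d-2$. Thus Theorem \ref{thm:main} contains the four preceding theorems.

\subsection*{Structure of the paper}

Section \ref{sec:strategy} describes the argument. Section \ref{sec:cancel} proves the cancellation estimate, and Section \ref{sec:exc} uses it to count exceptional directions. Section \ref{sec:path} constructs paths avoiding sparse sets of directions. Theorem \ref{thm:main} is proved in Section \ref{sec:final}, and Corollary \ref{cor:ex} in Appendix \ref{sec:ex}. The one deep result we use is Shmerkin's theorem on $L^q$ dimensions and slices \cite{Sh19}, which enters in Lemma \ref{lem:slices}.

\section{Proof strategy}\label{sec:strategy}

\subsection{Counting exceptional hyperplanes}

Let $\mu$ be a measure of dimension $s>1$ on $\R^d$. Call the hyperplane $\{v\cdot z=t\}$ exceptional at scale $\delta$ if the part of $\pi_v\mu$ with frequencies near $1/\delta$ is not small at $t$. The $L^1$ and logarithmic moment estimates in \cite{JS26a,JS26b} average over $t$. To find an interval we need directions with no exceptional $t$ at all.

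We show that there are at most $\delta^{-1-\eps}$ separated exceptional hyperplanes, whatever $d$ is, provided that the slices of the support are no larger than expected. A slab of width $\delta$ has mass about $\delta$, so a larger family of slabs overlaps heavily. Two slabs meeting at angle $\phi$ stay together over a distance $\delta/\phi$, and along this distance the oscillations they carry move out of phase. Heavy overlap forces such meetings at a positive proportion of the angular scales, and the resulting cancellations give a power saving.

The principle of gaining at many scales through a slowly varying majorant is Dolgopyat's \cite{Dol98}. Our use of a tree is modelled on the proof of the fractal uncertainty principle by Dyatlov and L.~Jin \cite{DJ18}. In our setting the family of slabs is arbitrary, and the branching of the tree is deduced from the overlap by an entropy argument. A different multiscale approach to exceptional projections of regular sets is due to Orponen \cite{Orp24}.

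\subsection{From hyperplanes to directions}

As in \cite{Sh14}, we split the digits of a homogeneous self-similar measure to write $\mu=\mu'*\mu''$, with $\dim\mu'$ just above $1$. One exceptional hyperplane for $\mu$ gives about $\delta^{-(s-1)}$ parallel ones for $\mu'$ when $s\le2$. Hence only about $\delta^{-(2-s)}$ directions are exceptional. In a direction that is not exceptional at any fine scale, the projected cylinders of a deep generation fall densely in an interval.

\subsection{Avoiding the exceptional directions}

Passing to a cylinder translates the direction on a torus of dimension $d-1$. Since the linear parts commute, we can use cylinders that all have the same linear part to adjust the position, and then append a short word to adjust the direction. The sequence of directions can therefore be planned in advance. The Diophantine condition spreads the reachable directions evenly at scale $\delta$ within $\delta^{-\tau}$ steps, while the exceptional ones have measure about $\delta^{d-1-(2-s)_+}$. Condition \eqref{eq:hyp} says that the product of these two numbers is small. We show that this suffices for one infinite sequence to avoid the exceptional sets of all the relevant scales. Along it we run a nested covering argument, in the spirit of the recurrent sets of Moreira and Yoccoz \cite{MY01}.

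\begin{remark}
Commutativity is what separates the choice of position from the choice of direction. The argument does not cover dense rotations in $\mathrm{SO}(d)$ for $d\ge3$.
\end{remark}

\section{Cancellation for oscillating slabs}\label{sec:cancel}

Let $N(Y,\rho)$ be the least number of balls of radius $\rho$ covering $Y$, and let $Y^{(\rho)}$ be the closed $\rho$-neighbourhood of $Y$. For $\mathcal V\subset\R^d\setminus\{0\}$, a \emph{$\mathcal V$-hyperplane} is a set $\{z:v\cdot z=t\}$ with $v\in\mathcal V$. We consider two conditions on a compact set $X\subset\R^d$. Both are required for all $z\in\R^d$ and $0<\rho\le R$.
\begin{itemize}
\item[(S1)] For each $\eps>0$ there is $C_\eps$ such that, for every $\mathcal V$-hyperplane $P$,
$$
 N\bigl(X\cap B(z,R)\cap P^{(\rho)},\rho\bigr)\le C_\eps(R/\rho)^{(s-1)_++\eps}.
$$
\item[(S2)] There are $C,\kappa>0$ such that, for every affine subspace $P$ of codimension two contained in a $\mathcal V$-hyperplane,
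$$
 N\bigl(X\cap B(z,R)\cap P^{(\rho)},\rho\bigr)\le C(R/\rho)^{s-1-\kappa}.
$$
\end{itemize}
For $d=2$ and $s>1$, condition (S2) is automatic.

Fix a real even Schwartz function $\varphi$ with $\widehat\varphi=1$ on $[-1,1]$ and $\widehat\varphi=0$ outside $[-2,2]$. Define $\psi$ by $\widehat\psi(\xi)=\widehat\varphi(\xi)-\widehat\varphi(2\xi)$.

\begin{theorem}\label{thm:cancel}
Let $s>1$ and $\mathcal V\subset\{v:|v|=1\}$, and let $X$ satisfy $(\mathrm S1)$ and $(\mathrm S2)$. For every $\eps>0$ there is $\eta\in(0,\eps)$ such that the following holds for all large $n$. Let $\lambda$ be a probability measure on $X$ with $\lambda(B(z,2^{-n}))\le2^{(\eta-s)n}$ for all $z$. Let $(v_l,t_l)_{l\in\mathcal T}$ be a finite $2^{-n}$-separated family in $\mathcal V\times\R$, and let $|c_l|=1$. Then
\begin{equation}\label{eq:cancel}
 \int\Bigl|\sum_{l\in\mathcal T}c_l\,\psi\bigl(2^n(v_l\cdot z-t_l)\bigr)\Bigr|\dd\lambda(z)
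 \le2^{\eps n}+2^{-(1+\eta)n}\#\mathcal T.
\end{equation}
\end{theorem}

Split $\mathcal T$ according to the face of the unit cube containing $v_l$, and permute and reflect the coordinates. Since $\eps$ is arbitrary, we may thus assume that $v_l=(a_l,1)$ with $a_l\in[-1,1]^{d-1}$. Write points as $z=(z',z_d)$. We dilate $X$, $\lambda$ and the numbers $t_l$ by $2^n$, keeping their names. Conditions (S1) and (S2) are unchanged, $X$ has diameter $O(2^n)$, and unit balls have mass at most $2^{(\eta-s)n}$.

\subsection{A slowly varying majorant}

Let $\mathcal H$ be the space of Schwartz functions with Fourier support in $\{1/2\le|\xi|\le2\}$, with the inner product norm
$$
 \|f\|^2=\int_\R|f(u)|^2(1+|u|)^{-4}\dd u.
$$
The translations $\mathsf T_tf=f(\cdot+t)$ satisfy $\|\mathsf T_tf\|\le(1+|t|)^2\|f\|$.

\begin{lemma}\label{lem:hilbert}
There is $A\ge1$ such that every $f\in\mathcal H$ satisfies $|f(0)|\le A\|f\|$, $\|f'\|\le A\|f\|$, and
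\begin{equation}\label{eq:noninv}
 |t|\,\|f\|\le A\|\mathsf T_tf-\ell f\|\qquad\text{for }|t|\le1/16\text{ and }\ell\in\R.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega$ be smooth, supported in $\{1/4\le|\xi|\le4\}$ and equal to $1$ on $\{1/2\le|\xi|\le2\}$. Then $f=f*\check\omega$, and Cauchy-Schwarz gives the first bound. We have $\|f*k\|\le\|f\|\int|k(t)|(1+|t|)^2\dd t$. So a Fourier multiplier acts on $\mathcal H$ with norm controlled by its $C^4$ norm on the support of $\omega$. This gives the second bound. For the third, the function $(e^{2\pi it\xi}-\ell)/t$ has modulus at least $|\sin2\pi t\xi|/|t|\ge1$ on that support. Its derivatives of positive order are bounded independently of $t$ and $\ell$. Its reciprocal is therefore a uniformly bounded multiplier.
\end{proof}

Define $g_l:\R^d\to\mathcal H$ by $g_l(z)=c_l\mathsf T_{v_l\cdot z-t_l}\psi$. Then
\begin{equation}\label{eq:decay}
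 0<\|g_l(z)\|\le C(1+|v_l\cdot z-t_l|)^{-2}.
\end{equation}
Partition $I_0=[-1,1]^{d-1}$ dyadically, so that a cube $I$ of level $b\in\{0,\ldots,n\}$ has side $|I|=2^{1-b}$. Only cubes containing some $a_l$ will be considered. Let $a_I$ be the centre of $I$, let $v_I=(a_I,1)$, and put $g_I=\sum_{a_l\in I}g_l$. At level $n$, set $G_I=\sum_{a_l\in I}\|g_l\|$. At the other levels, set
\begin{equation}\label{eq:G}
 G_I=\max\Bigl\{\|g_I\|,\ \frac34\sum_{I'}G_{I'}\Bigr\},\qquad
 \chi_I=\frac{G_I}{\sum_{I'}G_{I'}},
\end{equation}
where $I'$ runs over the children of $I$. Then $\|g_I\|\le G_I$ and $3/4\le\chi_I\le1$.

\begin{lemma}\label{lem:slow}
For all $z$ and $w=(w',w_d)$, with $|w'|_1$ denoting the $\ell^1$ norm,
\begin{align}
 \|g_I(z+w)-\mathsf T_{v_I\cdot w}g_I(z)\|
 &\le e^{2|v_I\cdot w|}\bigl(e^{A|I||w'|_1}-1\bigr)G_I(z),\label{eq:slow1}\\
 G_I(z+w)&\le e^{2|v_I\cdot w|+A|I||w'|_1}G_I(z).\label{eq:slow2}
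\end{align}
\end{lemma}

\begin{proof}
Let $D_I=\nabla_{z'}-a_I\partial_{z_d}$. On our functions $\partial_{z_d}$ acts as differentiation in $\mathcal H$, and so has norm at most $A$. We claim that, for every multi-index $\nu$,
\begin{equation}\label{eq:der}
 \|D_I^\nu g_I\|\le(A|I|)^{|\nu|_1}G_I.
\end{equation}
At level $n$ this follows from $D_Ig_l=(a_l-a_I)\partial_{z_d}g_l$. Suppose it holds for the children $I'$ of $I$. We have $D_I=D_{I'}+(a_{I'}-a_I)\partial_{z_d}$ and $|a_{I'}-a_I|=|I|/4$. Hence
$$
 \|D_I^\nu g_{I'}\|\le(A|I|/2+A|I|/4)^{|\nu|_1}G_{I'}.
$$
Summing over $I'$ gives \eqref{eq:der} for $\nu\ne0$. The case $\nu=0$ holds by definition.

Taylor's formula gives $g_I(z+w)=\mathsf T_{v_I\cdot w}\exp(w'\cdot D_I)g_I(z)$. With \eqref{eq:der}, this proves \eqref{eq:slow1} and bounds $\|g_I(z+w)\|$ by the right side of \eqref{eq:slow2}. At level $n$, \eqref{eq:slow2} follows from $2|v_l\cdot w|\le2|v_I\cdot w|+|I||w'|_1$. It passes from the children to $I$ by \eqref{eq:G}, because
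$2|v_{I'}\cdot w|+A|I'||w'|_1\le2|v_I\cdot w|+A|I||w'|_1$.
\end{proof}

\subsection{Points where no cancellation occurs}

Let $k_0\le k_1$ be positive integers and let $\omega,\delta>0$. We say that $z$ \emph{branches} at $I$ if there are two cubes $I^1,I^2$, lying $k_0$ levels below $I$ and having disjoint closures, with $G_{I^i}(z)\ge\omega G_I(z)$ for $i=1,2$. We say that $z$ is \emph{aligned} at $I$ if
$$
 \sum_JG_J(z)\le(1+\delta)G_I(z),
$$
where $J$ runs over the cubes $k_1$ levels below $I$.

\begin{lemma}\label{lem:local}
Given $k_0$, $\omega$ and $\zeta>0$, there are $k_1$ and $\delta$ with the following property. If $z$ branches and is aligned at $I$, then there is $e\in\R^{d-1}$ with $|e|=1$ such that
$$
 |I|\,|e\cdot w'|\le\zeta
$$
whenever $z+w$ is aligned at $I$, $|I||w'|_1\le1/16$ and $|v_I\cdot w|\le2$.
\end{lemma}

\begin{proof}
In this proof $C$ denotes an absolute constant. Take $\delta<1/3$. At an aligned point,
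$\frac34\sum_{I'}G_{I'}\le\frac34\sum_JG_J<G_I$,
so $f=g_I/G_I$ is a unit vector. The numbers $G_J-\operatorname{Re}\langle g_J,f\rangle$ are nonnegative, and their sum is $\sum_JG_J-G_I\le\delta G_I$. Therefore
\begin{equation}\label{eq:parallel}
 \|g_J-G_Jf\|^2\le2G_J\bigl(G_J-\operatorname{Re}\langle g_J,f\rangle\bigr)\le3\delta G_I^2
\end{equation}
at every aligned point.

Since $z$ branches, there are cubes $J_i\subset I^i$, lying $k_1$ levels below $I$, with $G_{J_i}(z)\ge2^{-dk_1}\omega G_I(z)$. Their centres satisfy $2^{-k_0}|I|\le|a_{J_1}-a_{J_2}|\le|I|$. Let $e$ be $a_{J_1}-a_{J_2}$ divided by its norm.

Take $w$ as in the statement and put $t_i=v_{J_i}\cdot w$, so that $|t_i|\le3$. By \eqref{eq:slow2}, $G_I(z+w)\le CG_I(z)$, and the ratios $\ell_i=G_{J_i}(z+w)/G_{J_i}(z)$ lie in $[1/C,C]$. Apply \eqref{eq:slow1} to $J_i$, use \eqref{eq:parallel} at both points, and divide by $G_{J_i}(z)$. This gives
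$$
 \|\ell_if(z+w)-\mathsf T_{t_i}f(z)\|\le C\Delta,\qquad
 \Delta=2^{-k_1}+2^{dk_1}\omega^{-1}\sqrt\delta.
$$
Eliminating $f(z+w)$ and applying $\mathsf T_{-t_2}$, we obtain
$\|\mathsf T_{t_1-t_2}f(z)-(\ell_1/\ell_2)f(z)\|\le C\Delta$.
Now $|t_1-t_2|=|(a_{J_1}-a_{J_2})\cdot w'|\le1/16$, so \eqref{eq:noninv} gives $|t_1-t_2|\le C\Delta$. Thus $|I||e\cdot w'|\le C2^{k_0}\Delta$. Choose first $k_1$ large and then $\delta$ small.
\end{proof}

\subsection{Proof of the cancellation estimate}

\begin{proof}[Proof of Theorem \ref{thm:cancel}]
Put $k_0=\lceil8d/\eps\rceil$ and $c_0=\eps/(16d)$. The other parameters will be chosen in the order $\omega$, $k$, $(k_1,\delta)$, $\eta$, and none depends on $n$. Let $\Omega=\int G_{I_0}\dd\lambda$. The integrand in \eqref{eq:cancel} is at most $AG_{I_0}$ by Lemma \ref{lem:hilbert}. If \eqref{eq:cancel} fails, then
\begin{equation}\label{eq:contra}
 A\Omega\ge2^{\eps n}\qquad\text{and}\qquad A\Omega\ge2^{-(1+\eta)n}\#\mathcal T.
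\end{equation}

Choose $z$ at random with law $G_{I_0}\lambda/\Omega$. Given $z$, choose cubes $I_0\supset I_1\supset\cdots\supset I_n$, passing to a child $I'$ with probability proportional to $G_{I'}(z)$. Finally choose $l$ with $a_l\in I_n$, with probability proportional to $\|g_l(z)\|$. For $J\subset I_b$ of level $b'$,
\begin{equation}\label{eq:trans}
 \PP(I_{b'}=J\mid z,I_b)=\frac{G_J(z)}{G_{I_b}(z)}\prod_{J\subsetneq I\subset I_b}\chi_I(z)\le\frac{G_J(z)}{G_{I_b}(z)}.
\end{equation}
The pair $(z,l)$ has density $\Omega^{-1}\|g_l(z)\|\prod_{b<n}\chi_{I_b}(z)$ with respect to the product of $\lambda$ and counting measure. Let $\Sigma_{l,j}=\{z:j\le v_l\cdot z-t_l<j+1\}$ for $j\in\Z$. By \eqref{eq:decay} and \eqref{eq:contra}, any Borel sets $Y_l$ satisfy
\begin{equation}\label{eq:dom}
 \E\Bigl[\mathbf1_{Y_l}(z)\prod_{b<n}\chi_{I_b}(z)^{-1}\Bigr]
 \le C2^{(1+\eta)n}\sup_{l,j}\lambda(Y_l\cap\Sigma_{l,j}).
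\end{equation}

\smallskip\noindent\textbf{Step 1: many levels branch.}
By separation and \eqref{eq:decay}, $G_I\le C$ at level $n$. So \eqref{eq:trans} and Jensen's inequality bound the conditional Shannon entropy from below:
$$
 H(I_n\mid z)\ge\E\log G_{I_0}(z)-C\ge-\log\E[G_{I_0}(z)^{-1}]-C=\log\Omega-C\ge\eps n/2
$$
for large $n$. By the chain rule,
$$
 \sum_{b=0}^{n-k_0}H(I_{b+k_0}\mid z,I_b)\ge k_0\eps n/2-Ck_0^2.
$$
Given $z$ and $I_b$, the entropy of $I_{b+k_0}$ is at most $dk_0$. If $z$ does not branch at $I_b$, then by \eqref{eq:trans} the values of probability at least $\omega$ have pairwise intersecting closures, so there are at most $2^{d-1}$ of them. Choose $\omega$, depending on $k_0$ and $d$, so small that the entropy is then at most $d$. The expected number of branching levels is therefore at least
$$
 \frac{\eps n}{2d}-\frac n{k_0}-Ck_0\ge4c_0n.
$$

\smallskip\noindent\textbf{Step 2: few points branch and are aligned at many levels.}
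Let $k$ be a large integer, and take $k_1,\delta$ from Lemma \ref{lem:local} with $\zeta=2^{-k}$. Fix an integer $b_*$ with $2^{b_*}\ge32d$, and put $L_b=2^{b-b_*}$. Call a level $b\in[k+b_*,n-k_1]$ \emph{active} for $(z,l)$ if $z$ branches and is aligned at the cube of level $b$ containing $a_l$. Let $Y_l$ be the set of $z\in X$ for which at least $c_0n$ levels are active.

Fix $l$ and $j$. Let $Q\subset\R^d$ be a dyadic cube of side $L_b$, where $b\ge k+b_*$, and consider its dyadic subcubes of side $L_{b-k}\ge1$. By (S1), the set $X\cap\Sigma_{l,j}\cap Q$ meets at most $C_12^{(s-1+\kappa c_0/4)k}$ of them.

Suppose that $b$ is active at a point $z$ of this set. Any other such point $z+w$ satisfies the hypotheses of Lemma \ref{lem:local}. Hence $|e\cdot w'|\le2^{b_*}L_{b-k}$ and $|v_l\cdot w|\le1$. All these points thus lie within $CL_{b-k}$ of one subspace of codimension two contained in a $\mathcal V$-hyperplane. By (S2), they meet at most $C_12^{(s-1-\kappa)k}$ subcubes. Here $C_1\ge1$ does not depend on $k$, and we fix $k$ so that $2C_1\le2^{\kappa c_0k/4}$.

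Each $z\in Y_l$ has at least $c_0n/k$ active levels in one residue class modulo $k$. There are at most $k2^{n/k+1}$ choices for this set of levels. For each choice, we descend through that residue class, from $O(1)$ cubes covering $X$ to cubes of bounded side, using the second bound at the chosen levels and the first at the others. Consequently
$$
 N(Y_l\cap\Sigma_{l,j},1)\le C(2C_1)^{n/k}2^{(s-1+\kappa c_0/4)n}2^{-\kappa c_0n}
 \le C2^{(s-1-\kappa c_0/2)n}.
$$
By \eqref{eq:dom} and $\chi_I\le1$,
\begin{equation}\label{eq:rare}
 \PP(z\in Y_l)\le C2^{(2\eta-\kappa c_0/2)n}.
\end{equation}

\smallskip\noindent\textbf{Step 3: most levels are aligned.}
By (S1), $\lambda(\Sigma_{l,j})\le C2^{(2\eta-1)n}$. Taking $Y_l=X$ in \eqref{eq:dom} and using Jensen's inequality, we get
$\E\sum_{b<n}\log\chi_{I_b}^{-1}\le3\eta n$
for large $n$. By \eqref{eq:trans} and $\chi_I\ge3/4$,
$$
 \frac{\sum_JG_J}{G_{I_b}}-1
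 =\E\Bigl[\prod_{i=b}^{b+k_1-1}\chi_{I_i}^{-1}-1\Bigm|z,I_b\Bigr]
 \le(4/3)^{k_1}\,\E\Bigl[\sum_{i=b}^{b+k_1-1}\log\chi_{I_i}^{-1}\Bigm|z,I_b\Bigr],
$$
where $J$ runs over the cubes $k_1$ levels below $I_b$. By Markov's inequality, the expected number of levels $b\le n-k_1$ at which $z$ is not aligned is at most $3\eta nk_1(4/3)^{k_1}/\delta$. Choose $\eta<\min\{\eps,\kappa c_0/4\}$ so that this is at most $c_0n$.

By Step 1, the expected number of active levels is now at least $2c_0n$ for large $n$. There are at most $n$ active levels, so $\PP(z\in Y_l)\ge c_0$. This contradicts \eqref{eq:rare}.
\end{proof}

\section{Exceptional directions for homogeneous systems}\label{sec:exc}

In case (I), a \emph{model} is a strongly separated system $\{z\mapsto rO_\alpha z+t:t\in D\}$ with $\alpha\notin\Q$. In case (II), it is a family of strongly separated systems $\{x\mapsto e^{-b_i}x+t:t\in D_i\}$, $1\le i\le d$, with $b_i/b_j\notin\Q$ for $i\ne j$. Its attractor is then the product $X=X_1\times\cdots\times X_d$ of their attractors. All digit sets have at least two elements.

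\subsection{Slices}

We use the following result of Shmerkin \cite[Theorem 1.11]{Sh19}. Let $T$ be a uniquely ergodic map of a compact metric space, with invariant measure $\PP$, and let $0<\lambda<1$. Let $\Delta(x)$ be probability measures on a fixed bounded interval, each with boundedly many atoms. Let $\mu_x$ be the law of $\sum_{n\ge0}\lambda^n\xi_n$, where the $\xi_n$ are independent with laws $\Delta(T^nx)$. Assume that every $\mu_x$ is non-atomic, and that $\Delta(x)$ and $\mu_x$ depend continuously on $x$ almost everywhere. Assume also that, for almost every $x$, there is $R$ such that for infinitely many $n$ the partial sums corresponding to distinct choices of $\xi_0,\ldots,\xi_{n-1}$ are $\lambda^{Rn}$-separated. Then, for \emph{every} $x$ and every $q>1$, the $L^q$ dimension of $\mu_x$ is
\begin{equation}\label{eq:shm}
 \min\Bigl\{1,\ \frac{\int\log\|\Delta(x)\|_q^q\dd\PP(x)}{(q-1)\log\lambda}\Bigr\}.
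\end{equation}

\begin{lemma}\label{lem:slices}
Let $X$ be the attractor of a model, let $s=\dim_HX$, and let $\mathcal V\subset\mathcal D$ be compact. Then $X$ satisfies $(\mathrm S1)$. If $s>1$, it also satisfies $(\mathrm S2)$.
\end{lemma}

\begin{proof}
\textbf{Exact slices.} We first show that
\begin{equation}\label{eq:exact}
 \overline{\dim}_B\bigl(X\cap\pi_v^{-1}\{y\}\bigr)\le(s-1)_+\qquad(v\in\mathcal D,\ y\in\R).
\end{equation}
In case (I) this is \cite[Corollary 8.3]{Sh19}; see also \cite{Wu19}. For products, bounds of this kind are in \cite{Sh19,CS24}, and we include the deduction from \eqref{eq:shm}.

Identify $\prod_i\R/b_i\Z$ with $\prod_i[0,b_i)$, and let $Z$ be the closure of the line $\R(1,\ldots,1)$ in this torus. Choose $0<b<\min_ib_i$ such that $Tx=x-(b,\ldots,b)$ is uniquely ergodic on $Z$; this excludes only countably many $b$. Put $\lambda=e^{-b}$. Let $\Delta(x)$ be the law of $\sum_{i:x_i<b}v_ie^{-x_i}t_i$, with the $t_i$ independent and uniform on $D_i$. Then $\mu_x$ is the image of the natural measure on $X$ under $z\mapsto\sum_iv_ie^{-x_i}z_i$.

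By strong separation, the difference of two distinct partial sums of length $n$ has the form $\sum_ic_ie^{-x_i}$, where $c$ ranges over a set of at most $C^n$ vectors, independent of $x$, with $|c|\ge C^{-n}$. Since $b_i/b_j\notin\Q$, the torus $Z$ projects onto every pair of coordinates. It therefore has a tangent vector $u$ with distinct coordinates. Along $x+tu$, $0\le t\le1$, the difference is given on boundedly many pieces by exponential polynomials $\sum_ic_i'e^{-u_it}$ with $|c'|\asymp|c|$. By the Tur\'an-Nazarov inequality \cite{Naz93}, such a polynomial has modulus at most $\eps|c|$ only on a subset of $[0,1]$ of measure $O(\eps^{1/(d-1)})$. Fubini's theorem and the Borel-Cantelli lemma now give the separation hypothesis. The continuity hypotheses hold outside the null set where some $x_i\in\{0,b\}$ or two atoms of $\Delta(x)$ collide.

Since $\PP(x_i<b)=b/b_i$, the value of \eqref{eq:shm} is $\min\{1,s\}$. Take $x=0$ and let $q\to\infty$. The projection of the natural measure then has every Frostman exponent below $\min\{1,s\}$, and \eqref{eq:exact} follows \cite[Lemmas 1.7 and 1.8]{Sh19}.

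\smallskip\noindent\textbf{Uniformity.} By strong separation there are an integer $N_0$ and a compact set $\mathcal M$ of invertible linear maps such that, for $R\le1$, every set $R^{-1}(X\cap B(z,R))$ is covered by $N_0$ translates of some $MX$ with $M\in\mathcal M$. The maps $M$ are similarities in case (I) and diagonal in case (II).

Let $\mathcal P$ consist of all translates of a compact family of linear subspaces of fixed dimension. Suppose that $\gamma>0$ and that $\overline{\dim}_B(MX\cap P)<\gamma$ for all $M\in\mathcal M$ and $P\in\mathcal P$. Each $MX\cap P$ has a finite cover by open balls of radii $r_i\le1/2$ with $\sum_ir_i^\gamma\le1/N_0$. The same balls cover the intersection of $M'X$ with a small neighbourhood of $P'$, for $(M',P')$ close to $(M,P)$. By compactness there is $c>0$ with the following property. If $R\le1$ and $\rho\le cR$, then $X\cap B(z,R)\cap P^{(\rho)}$ is covered by balls of radii $R_i\in[cR,R/2]$ with $\sum_iR_i^\gamma\le R^\gamma$. Iterate this until all radii are below $\rho/c$. They are then at least $\rho$, so
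$$
 N\bigl(X\cap B(z,R)\cap P^{(\rho)},\rho\bigr)\le C(R/\rho)^\gamma\qquad(P\in\mathcal P).
$$
This extends to $R>1$ because $X$ is bounded. With \eqref{eq:exact}, it proves (S1).

\smallskip\noindent\textbf{Codimension two.} Only case (II) needs an argument. Let $P$ have codimension two and lie in a hyperplane with normal $v\in\mathcal D$. We may write $P=\{v\cdot z=t,\ v'\cdot z=t'\}$, where the support $S$ of $v'$ is a nonempty proper subset of $\{1,\ldots,d\}$. Put $s_S=\sum_{i\in S}\dim_HX_i$. Apply (S1) first to $\prod_{i\in S}X_i$ and the second equation, and then to $\prod_{i\notin S}X_i$ and the first; for a single factor (S1) is trivial. This gives
$$
 \overline{\dim}_B(X\cap P)\le(s_S-1)_++(s-s_S-1)_+<s-1.
$$
There are finitely many sets $S$, so the uniformity argument yields (S2).
\end{proof}

\subsection{Counting exceptional directions}

Fix a model with attractor $X$ of dimension $s>1$, and a compact set $\mathcal V\subset\mathcal D\cap\{|v|=1\}$. Let $0<h<1$. In case (I), let $\mathcal W_h$ consist of all $N$-fold compositions of the maps of the model, where $N$ is least with $r^N\le h$. In case (II), stop in this way in each coordinate and take products. The maps in $\mathcal W_h$ have a common linear part $A_h$, whose singular values are comparable to $h$, and $\#\mathcal W_h\ge h^{-s}$. Let $\mu_h$ be the uniform probability measure on the points $W(0)$, $W\in\mathcal W_h$. Write $\varphi_n(t)=2^n\varphi(2^nt)$ and $\psi_n(t)=2^n\psi(2^nt)$, so that $\psi_n=\varphi_n-\varphi_{n-1}$.

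\begin{proposition}\label{prop:exc}
For every $\sigma>(2-s)_+$ there is $\eta_0\in(0,1)$ such that, for all large $n$ and all $h\le2^{-(1-\eta_0)n}$, the set
$$
 B_{h,n}=\bigl\{v\in\mathcal V:\|\psi_n*\pi_v\mu_h\|_\infty>2^{-\eta_0n}\bigr\}
$$
satisfies $N(B_{h,n},2^{-n})\le2^{\sigma n}$.
\end{proposition}

\begin{proof}
Take $\eps\in(0,1)$ with $(2-s)_++9\eps<\sigma$. Choose integers $0<k<k'$ such that $s'=sk/k'$ lies in $(1,1+\eps)$, and put $s''=s-s'$. In the digit expansions, separate the positions congruent to $0,\ldots,k-1$ modulo $k'$ from the others. This gives $X=X'+X''$ and $\mu_h=\mu_h'*\mu_h''$. The sets $X'$ and $X''$ are attractors of models, of dimensions $s'$ and $s''$. Appending fixed tails shows that translates of $\mu_h'$ and $\mu_h''$ are supported on $X'$ and $X''$. By strong separation, $\mu_h'(B(z,\rho))\le C\max\{\rho,h\}^{s'}$, and likewise for $\mu_h''$.

By Lemma \ref{lem:slices}, Theorem \ref{thm:cancel} applies to $X'$. Let $\eta<\eps$ be the resulting constant, and put $\eta_0=\eta/(2d)$. For large $n$, balls of radius $2^{-n}$ have $\mu_h'$-mass at most $2^{(\eta-s')n}$ and $\mu_h''$-mass at most $2^{(\eta-s'')n}$. Put $F_v=|\psi_n*\pi_v\mu_h'|$. By (S1),
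\begin{equation}\label{eq:upper}
 F_v\le2^{2\eta n},\qquad
 \pi_v\mu_h''\bigl(B(t,2^{-n})\bigr)\le2^{(2\eta-\min\{s'',1\})n}.
\end{equation}

If $v\in B_{h,n}$, then $\int F_v(y-t)\dd\pi_v\mu_h''(t)>2^{-\eta_0n}$ for some $y$. By the first bound in \eqref{eq:upper}, the set of $t$ with $F_v(y-t)\ge2^{-\eta_0n-1}$ has measure at least $2^{-3\eta n}$. By the second, it contains at least $2^{(\min\{s'',1\}-5\eta)n}$ points that are $2^{-n}$-separated.

Suppose that $B_{h,n}$ contains $M$ points that are $2^{-n}$-separated. We obtain a $2^{-n}$-separated family $(v_l,t_l)_{l\in\mathcal T}$ with
$$
 \#\mathcal T\ge M2^{(\min\{s'',1\}-5\eta)n},\qquad F_{v_l}(t_l)\ge2^{-\eta_0n-1}.
$$
Theorem \ref{thm:cancel}, with suitable signs $c_l$, gives
$$
 2^{-\eta_0n-1}\#\mathcal T\le\sum_lF_{v_l}(t_l)\le2^{(1+\eps)n}+2^{-\eta n}\#\mathcal T.
$$
Hence $\#\mathcal T\le2^{(1+2\eps)n}$ for large $n$. Since $1-\min\{s'',1\}\le(2-s)_++\eps$, it follows that $M\le2^{\sigma n}$.
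\end{proof}

The exponent $2-s$ is the one in Falconer's bound \cite{Fa82} for the directions in which a planar set projects to zero length. Here it controls the projected measure in the supremum norm.

\subsection{Lower bounds in the remaining directions}

Let $n(h)$ be the largest $n$ with $h\le2^{-(1-\eta_0)n}$. Note that $h2^{n(h)}\to\infty$ as $h\to0$. Thus Proposition \ref{prop:exc} gives information at scales well below the size of the cylinders.

\begin{lemma}\label{lem:lower}
There are $c,R>0$ such that, for every sufficiently large $n_0$, there is $\rho\in(0,1)$ with the following property. Let $0<\rho'<1$, and let $h$ be sufficiently small in terms of $n_0$ and $\rho'$. If $v\in\mathcal V$ lies in none of the sets $B_{h,n}$, $n_0<n\le n(h)$, then there is $y_v\in[-R,R]$ such that
$$
 \#\{W\in\mathcal W_h:|v\cdot W(0)-y|\le\rho'h\}\ge c\rho'h^{1-s}
 \qquad\text{whenever }|y-y_v|\le\rho.
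$$
\end{lemma}

\begin{proof}
Put $f_n=\varphi_n*\pi_v\mu_h$. Choose $R$ so that all the measures $\pi_v\mu_h$ are supported in $[-R+1,R-1]$. For large $n_0$ we have $\int_{-R}^Rf_{n_0}\ge1/2$, so $f_{n_0}(y_v)\ge1/(4R)$ for some $y_v\in[-R,R]$. Since $|f_{n_0}'|\le C4^{n_0}$, there is $\rho=\rho(n_0)$ such that $f_{n_0}(y)\ge1/(8R)$ for $|y-y_v|\le\rho$. By the hypothesis on $v$, $\|f_{n(h)}-f_{n_0}\|_\infty\le C2^{-\eta_0n_0}$.

Fix a real Schwartz function $\phi\le\mathbf1_{[-1,1]}$ with $\int\phi>0$ and with $\widehat\phi$ compactly supported. One can take a small multiple of $(1-t^2)\varphi(Mt)^2$, with $M$ large. Put $\ell=\rho'h$. For small $h$, the Fourier support of $\phi(\cdot/\ell)$ lies in $[-2^{n(h)},2^{n(h)}]$. Therefore, for $|y-y_v|\le\rho$,
$$
 \pi_v\mu_h([y-\ell,y+\ell])\ge\int\phi\Bigl(\frac{t-y}\ell\Bigr)f_{n(h)}(t)\dd t
 \ge\ell\Bigl(\frac1{8R}\int\phi-C4^{n_0}\ell-C2^{-\eta_0n_0}\Bigr).
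$$
This is at least $c\ell$ if $n_0$ is large and $h$ is small. Multiply by $\#\mathcal W_h\ge h^{-s}$.
\end{proof}

\section{Paths avoiding sparse sets of directions}\label{sec:path}

In this section, $\alpha_1,\ldots,\alpha_q\in\T^p$ satisfy, for some $c\in(0,1)$,
\begin{equation}\label{eq:dio-torus}
 \max_j\|k\cdot\alpha_j\|_\T\ge c|k|^{-\tau}\qquad(k\in\Z^p\setminus\{0\}).
\end{equation}
For $\mathbf n\in\Z^q$, write $\mathbf n\cdot\bm\alpha=\sum_jn_j\alpha_j$.

\subsection{Non-concentration of orbits}

\begin{lemma}\label{lem:equi}
Let $0<\delta<1$ and $R\ge\delta^{-\tau}$. For all $x\in\R^q$ and $\theta\in\T^p$,
$$
 \#\{\mathbf n\in\Z^q:|\mathbf n-x|\le R,\ \dist(\mathbf n\cdot\bm\alpha,\theta)\le\delta\}\le C\delta^pR^q.
$$
\end{lemma}

\begin{proof}
Take a Schwartz function $\Phi\ge\mathbf1_{[-1,1]}$ with $\widehat\Phi$ supported in $(-c,c)$. The count is at most
$$
 \sum_{\mathbf n\in\Z^q}\sum_{m\in\Z^p}\Phi^{\otimes q}\Bigl(\frac{\mathbf n-x}R\Bigr)\,
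 \Phi^{\otimes p}\Bigl(\frac{\mathbf n\cdot\bm\alpha+m-\theta}\delta\Bigr).
$$
Apply Poisson summation in $m$ and then in $\mathbf n$. A frequency $k\in\Z^p$ contributes only if $|k|<1/\delta$ and $\|k\cdot\alpha_j\|_\T<c/R\le c\delta^\tau$ for all $j$. By \eqref{eq:dio-torus} this forces $k=0$, so the sum equals $\widehat\Phi(0)^{p+q}\delta^pR^q$.
\end{proof}

\subsection{Construction of the path}

A random path would meet an exceptional set sooner or later. We instead write the path as a sum of slowly moving pieces, one for each range of scales. We fix these pieces one at a time by the method of conditional expectations \cite{ES73}.

\begin{proposition}\label{prop:path}
Let $0<\sigma<p-\tau$. For all sufficiently large $n_0$ the following holds. Let $n_1>n_0$, let $\gamma\in\T^p$, and let $B_n\subset\T^p$ satisfy $N(B_n,2^{-n})\le2^{\sigma n}$ for $n_0<n\le n_1$. Then there is a sequence $(\theta_m)_{m\ge0}$ in $\T^p\setminus\bigcup_nB_n$ with
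$$
 \theta_{m+1}=\theta_m+\gamma+\mathbf k_m\cdot\bm\alpha,\qquad\mathbf k_m\in\{-1,0,1\}^q.
$$
\end{proposition}

\begin{proof}
Fix an integer $Q$ with $2^{(p-\tau-\sigma)Q}\ge32$. Let $\widetilde B_j$ be the union of the given sets $B_n$ with $jQ<n\le(j+1)Q$. Only indices $j_0\le j\le j_1$ occur, where $j_0=\lfloor n_0/Q\rfloor\ge1$. Put
$$
 R_j=2^{\lceil\tau Q(j+1)\rceil},\qquad L_j=2^{j+1}R_j,\qquad
 \Theta(m,x)=m\gamma+\lfloor x\rfloor\cdot\bm\alpha\quad(x\in\R^q),
$$
with integer parts taken coordinatewise. If $x$ is uniform in a cube of side between $R_j$ and $2R_j$, then Lemma \ref{lem:equi} gives
\begin{equation}\label{eq:hit}
 \PP\bigl(\Theta(m,x)\in\widetilde B_j\bigr)\le C2^{(\sigma-p)Qj}\le C_016^{-j}/L_j.
\end{equation}

For $j_0\le j\le j_1$ and $i\ge0$, let the nodes $\xi_{j,i}$ be independent and uniform in $[0,2R_j]^q$. Let $x_j$ be the piecewise linear path with $x_j(iL_j)=\xi_{j,i}$. Put $x=\sum_jx_j$ and $\theta_m=\Theta(m,x(m))$. The speed of $x_j$ is at most $2^{-j}$, so the increments of $(\theta_m)$ have the required form for every choice of nodes. Let $Z_{j,i}$ be the number of integers $m\in[iL_j,(i+1)L_j)$ with $\theta_m\in\bigcup_{j'\ge j}\widetilde B_{j'}$.

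Define $\eps_{j_1+1}=0$ and $\eps_j=9(\eps_{j+1}+C_016^{-j})$. We fix the nodes for $j=j_1,j_1-1,\ldots,j_0$ in turn. We arrange that, once the nodes with first index at least $j$ are fixed, the expectation of each $Z_{j,i}$ over the remaining nodes is at most $\eps_j$.

Suppose this has been done for $j+1$. Since $L_j$ divides $L_{j+1}$, the sets $\widetilde B_{j'}$ with $j'>j$ contribute at most $\eps_{j+1}$ to $\E Z_{j,i}$. At each time $m$, one of the two nodes defining $x_j(m)$ has weight at least $1/2$. Conditional on all the other nodes, $x(m)$ is uniform in a cube of side between $R_j$ and $2R_j$. So \eqref{eq:hit} gives $\E Z_{j,i}\le\eps_j/9$.

The conditional expectation of $Z_{j,i}$ given the nodes of $x_j$ is a function $\Phi_i(\xi_{j,i},\xi_{j,i+1})\ge0$. Call a value $\xi$ of the node $\xi_{j,i}$ good if the mean of $\Phi_i(\xi,\cdot)$ is at most $\eps_j/3$. By Markov's inequality, good values have probability at least $2/3$. For good $\xi$, we also have $\Phi_i(\xi,\cdot)\le\eps_j$ with probability at least $2/3$. We can therefore choose $\xi_{j,0},\xi_{j,1},\ldots$ successively, all good, with $\Phi_i(\xi_{j,i},\xi_{j,i+1})\le\eps_j$ for every $i$. This completes the inductive step.

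When all the nodes are fixed,
$$
 Z_{j_0,i}\le\eps_{j_0}\le C_0\sum_{j\ge j_0}9^{j-j_0+1}16^{-j}\le21C_016^{-j_0}.
$$
For large $n_0$ this is less than one, so every $Z_{j_0,i}$ vanishes.
\end{proof}

\section{Intervals and dimensions of fibres}\label{sec:final}

Let $E$ be as in Theorem \ref{thm:main}. In case (I), let $\mathcal G$ be the semigroup of all compositions of the defining maps. In case (II), let it consist of the maps $\Psi_1\times\cdots\times\Psi_d$, where $\Psi_i$ is a possibly empty composition of the $S_{ij}$. Each $\Psi\in\mathcal G$ maps $E$ into itself. If $A_\Psi$ is its linear part, then $\pi_v\circ\Psi$ differs from $\pi_{A_\Psi^Tv}$ by a constant.

In case (II), replacing $K_i$ by $-K_i$ preserves the hypotheses. In proving (a) and (b), we may therefore restrict to vectors with positive coordinates.

\subsection{Subsystems and directions}

The first lemma is a variant of the approximation arguments in \cite{PS09} and \cite[Lemma 5.1]{JS26b}.

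\begin{lemma}\label{lem:sub}
There are models made of compositions of the defining maps whose attractors have dimension arbitrarily close to $\dim_HE$. For each of them there is $c>0$ such that the sets $W(E)$, $W\in\mathcal W_h$, are $ch$-separated for every $h$.
\end{lemma}

\begin{proof}
Let $K$ be $E$ in case (I), or one of the factors in case (II), and let $t<\dim_HK$. For small $r$ there are at least $r^{-t}$ pairwise disjoint cylinders of $K$ with contraction ratio comparable to $r$. Their words have length $O(\log(1/r))$, so their linear parts take only $(\log(1/r))^{O(1)}$ values, even if reflections occur. The most frequent value gives a homogeneous system with disjoint images of $K$ and dimension at least $t-o(1)$.

Replace this system by its $N$-fold compositions, with $N$ even, and compose each of them on the right with one word of bounded length. The images of $K$ remain disjoint, which gives the separation statement. The dimension changes by $o(1)$ as $N\to\infty$. It remains to choose the extra words.

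In case (I), $\mathcal G$ contains an irrational rotation. Under $(D)_\tau$ this is clear. In Theorem \ref{thm:refl}, the orientation-preserving subgroup is generated by the given rotations and by the products of two given reflections, so one of these is irrational. Appending either this map or the identity makes the common angle irrational.

In case (II), call a factor $K_i$ lattice if its numbers $\beta_{ij}$ are all commensurable. Two lattice factors are incommensurable with each other, by \eqref{eq:dio-sum} for $t$ supported on those two coordinates. Treat the other factors one at a time. If $b$ is the current logarithmic contraction of the $i$th factor, choose $j$ with $\beta_{ij}/b\notin\Q$. The numbers $b+2n\beta_{ij}$, $0\le n<d$, are pairwise incommensurable. One of them is therefore incommensurable with the logarithms of all the factors already fixed, and we append $S_{ij}^{2n}$.
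\end{proof}

Put $p=d-1$. We parametrise directions by $\theta\in\T^p$, identified with $[0,1)^p$:
$$
 v_\theta=e_\theta/|e_\theta|\ \text{ in (I)},\qquad
 v_\theta=\bigl(e^{-2\beta_{11}\theta_1},\ldots,e^{-2\beta_{p1}\theta_p},1\bigr)\ \text{ in (II)}.
$$
Then $|v_\theta|=1$ and $\dist(\theta,\theta')\le C|v_\theta-v_{\theta'}|$. The closure $\mathcal V_0$ of $\{v_\theta\}$ is a compact subset of $\mathcal D$.

\begin{lemma}\label{lem:steer}
Assume $(D)_\tau$ or $(D)''_\tau$, and fix a model. There are $\alpha_1,\ldots,\alpha_q\in\T^p$ satisfying \eqref{eq:dio-torus}, and a finite set $\mathcal U\subset\mathcal G$, with the following properties.
\begin{itemize}
\item[(i)] For each $h$ there is $\gamma_h\in\T^p$ such that, for all $\theta$ and all $\mathbf k\in\{-1,0,1\}^q$, some $U\in\mathcal U$ makes $(A_hA_U)^Tv_\theta$ a positive multiple of $v_{\theta+\gamma_h+\mathbf k\cdot\bm\alpha}$.
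\item[(ii)] Let $v\in\mathcal D$, with positive coordinates in case $(\mathrm{II})$. Then every $v_\theta$ is a limit of positive multiples of vectors $A_\Psi^Tv$ with $\Psi\in\mathcal G$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that \eqref{eq:dio-torus} makes the group generated by the $\alpha_j$, and hence also the semigroup, dense in $\T^p$.

In case (I), take the given angles. Since $O_\alpha^Te_\theta=e_{\theta-\alpha}$, the map $U=S_1^{1-k_1}\circ\cdots\circ S_m^{1-k_m}$ satisfies (i). Density gives (ii).

In case (II), use the formula for $v_\theta$ to parametrise all positive directions by $\theta\in\R^p$. The map $S_{ij}^2$, acting on the $i$th coordinate, translates $\theta$ by a vector $\alpha_{ij}$. For $i<d$ this is $\beta_{ij}/\beta_{i1}$ times the $i$th basis vector, and $\alpha_{dj}=-(\beta_{dj}/\beta_{i1})_{i<d}$. For $k\in\Z^p\setminus\{0\}$, put $t_i=k_i/\beta_{i1}$ for $i<d$ and $t_d=-\sum_{i<d}t_i$. Then $k\cdot\alpha_{ij}=t_i\beta_{ij}$ and $|t|\asymp|k|$. So \eqref{eq:dio-torus} follows from \eqref{eq:dio-sum}, applied to a fixed integer multiple of $t$.

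The map $A_h$ translates $\theta$ by a vector that is bounded uniformly in $h$. To obtain $U$, apply each $S_{ij}^2$ exactly $1+k_{ij}$ times. Then apply $S_{d1}^2$ a fixed number of times, large enough to make all coordinates of $\theta$ negative. Finally, apply the maps $S_{i1}^2$, $i<d$, boundedly often to return to $[0,1)^p$. These last translations are integral, so (i) holds.

For (ii), fix finitely many compositions of the $S_{ij}^2$ whose translations are $\eps$-dense modulo $\Z^p$. Apply a sufficiently high power of $S_{d1}^2$, then a suitable one of these compositions, and then integral translations as before.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Choice of the directions.} Assume first the Diophantine hypothesis. By Lemma \ref{lem:sub} and \eqref{eq:hyp}, there are a model of dimension $s>\dim_HE-\eps/2$ and numbers $\sigma,\sigma'$ with
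$$
 (2-s)_+<\sigma<\sigma'<p-\tau.
$$
Apply Proposition \ref{prop:exc} with $\mathcal V_0$ and $\sigma$. If $n_0$ is large, then for every $h$ the sets
$$
 B_n=\{\theta:v_\theta\in B_{h,n}\},\qquad n_0<n\le n(h),
$$
satisfy $N(B_n,2^{-n})\le2^{\sigma'n}$. Fix such an $n_0$, large enough also for Lemma \ref{lem:lower} and for Proposition \ref{prop:path} with $\sigma'$. Let $\rho$ be given by Lemma \ref{lem:lower}. By Proposition \ref{prop:path} and Lemma \ref{lem:steer}(i), for every small $h$ there are $\theta_m\notin\bigcup_nB_n$ and $U_m\in\mathcal U$ such that the vectors $v_m=v_{\theta_m}$ satisfy
\begin{equation}\label{eq:plan}
 (A_hA_{U_m})^Tv_m=h_mv_{m+1},\qquad c_1h\le h_m\le h/c_1\qquad(m\ge0).
\end{equation}
Here $c_1\in(0,1)$ does not depend on $h$, because $\mathcal U$ is finite.

In the setting of Theorem \ref{thm:refl}, take instead $(2-s)_+<\sigma<\sigma'<1$. Choose $n_0$ so large that $\bigcup_nB_n$ has measure less than $1/2$. Let every $U_m$ be one fixed orientation-reversing map $U$. Then $(A_hA_U)^T$ acts on directions by $\theta\mapsto\gamma-\theta$ for some $\gamma$. There is $\theta_0$ such that neither $\theta_0$ nor $\gamma-\theta_0$ lies in $\bigcup_nB_n$, and alternating between them gives \eqref{eq:plan}. Lemma \ref{lem:steer}(ii) also holds, since $\mathcal G$ contains an irrational rotation. The rest of the proof is the same in all cases.

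Put $\rho'=c_1\rho/4$. Let $h$ be small, and let $y_m=y_{v_m}\in[-R,R]$ be the points given by Lemma \ref{lem:lower}.

\smallskip\noindent\textbf{The nested covering.} Let $\mathbf B\supset E$ be a closed disc in case (I), or a closed cube in case (II), that is centred at $0$ and mapped into itself by $\mathcal G$. Let $\mathcal A$ be the algebra of scalar multiples of rotations in case (I), and of diagonal matrices in case (II). Let $\eps_0>0$ be small compared with $\rho'h$. Suppose that $F$ is $C^1$ on $\mathbf B$ and
\begin{equation}\label{eq:near}
 \nabla F(z)=M(z)v_0,\qquad M(z)\in\mathcal A,\quad\|M(z)-\mathrm{Id}\|\le\eps_0\qquad(z\in\mathbf B).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
 \dim_H\bigl(E\cap F^{-1}\{y\}\bigr)\ge\dim_HE-1-\eps
 \qquad\text{whenever }|y-F(0)-y_0|\le\rho/2.
\end{equation}

Fix such a $y$, and put $\lambda_m=h_0\cdots h_{m-1}$. A map of generation $m$ is a composition $\Psi=W_0U_0\cdots W_{m-1}U_{m-1}$ with $W_i\in\mathcal W_h$. By \eqref{eq:plan}, $A_\Psi^Tv_0=\lambda_mv_m$. In particular, all singular values of $A_\Psi$ are comparable to $\lambda_m$. Conjugation by $A_\Psi^T$ preserves the operator norm on $\mathcal A$. So \eqref{eq:near} gives $|\nabla(F\circ\Psi)-\lambda_mv_m|\le C\eps_0\lambda_m$, and
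\begin{equation}\label{eq:lin}
 |F(\Psi z)-F(\Psi0)-\lambda_mv_m\cdot z|\le C\eps_0\lambda_m\le\rho'h\lambda_m\qquad(z\in\mathbf B).
\end{equation}

Put $t(\Psi)=(y-F(\Psi0))/\lambda_m$, and call $\Psi$ \emph{alive} if $|t(\Psi)-y_m|\le\rho/2$. The identity is alive. Suppose that $\Psi$ is alive, and let
$$
 t^*=t(\Psi)-v_m\cdot A_hU_m(0)-h_my_{m+1}.
$$
Then $t^*=t(\Psi)+O(h)$, so $|t^*-y_m|\le\rho$ for small $h$. Apply \eqref{eq:lin} at the point $z=WU_m(0)=W(0)+A_hU_m(0)$. This gives
$$
 h_m\,|t(\Psi WU_m)-y_{m+1}|\le|t^*-v_m\cdot W(0)|+\rho'h.
$$
Since $2\rho'h\le h_m\rho/2$, the map $\Psi WU_m$ is alive whenever $|v_m\cdot W(0)-t^*|\le\rho'h$. By Lemma \ref{lem:lower}, every alive map therefore has at least $N=\lceil c\rho'h^{1-s}\rceil$ alive children.

Keep exactly $N$ children at each step. Along an infinite branch, the sets $\Psi(\mathbf B)$ shrink to a point $z\in E$. We have $F(z)=y$, because $|y-F(\Psi0)|\le C\lambda_m$. By Lemma \ref{lem:sub}, the retained sets $\Psi(E)$ of generation $m$ are $c(c_1h)^m$-separated. Give each of them mass $N^{-m}$. The mass distribution principle yields
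$$
 \dim_H\bigl(E\cap F^{-1}\{y\}\bigr)\ge\frac{\log(c\rho'h^{1-s})}{\log(1/(c_1h))}.
$$
The right side tends to $s-1$ as $h\to0$. We fix $h$ so small that \eqref{eq:claim} holds. This also fixes $v_0$ and $\eps_0$.

\smallskip\noindent\textbf{Proof of (a) and (b).} Every vector close to $v_0$ has the form $Mv_0$ with $M\in\mathcal A$ close to the identity. By Lemma \ref{lem:steer}(ii), each $v\in\mathcal V$ therefore admits $\Psi\in\mathcal G$ and $a>0$ such that $F=a\,\pi_{v'}\circ\Psi$ satisfies \eqref{eq:near} for all $v'$ near $v$. The bi-Lipschitz map $\Psi$ sends fibres of $F$ in $E$ into fibres of $\pi_{v'}$ in $E$. Thus \eqref{eq:claim} and the compactness of $\mathcal V$ give (a).

For (b), let $v=\nabla F(z)\in\mathcal D$. Choose $\Psi_0\in\mathcal G$ with $\Psi_0(\mathbf B)$ so close to $z$ that $\nabla F=Mv$ on this set, with $M\in\mathcal A$ close to the identity. Replacing $\Psi_0$ by $\Psi_0^2$, we may assume that $A_{\Psi_0}$ has positive entries on the diagonal in case (II). Apply Lemma \ref{lem:steer}(ii) to $A_{\Psi_0}^Tv$. It gives $\Psi$ and $a>0$ such that $aF\circ\Psi_0\circ\Psi$ satisfies \eqref{eq:near}, and (b) follows.

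\smallskip\noindent\textbf{Proof of (c).} Fix $v\in\mathcal D$. For $y\in\pi_vE$ and $0<r<1$, there is $\Psi\in\mathcal G$ with singular values comparable to $r$ and with $y\in\pi_v\Psi(E)\subset[y-r,y+r]$. The vectors $r^{-1}A_\Psi^Tv$ lie in a fixed compact subset of $\mathcal D$. By (a), $[y-r,y+r]$ contains an open interval of length $cr$ on which \eqref{eq:fibre} holds, with $c$ independent of $y$ and $r$. This interval lies in $\pi_vE$.

Hence $\pi_vE$ is the closure of its interior. Its boundary and the set of $y\in\pi_vE$ where \eqref{eq:fibre} fails are uniformly porous, and so have dimension less than one. Letting $\eps\to0$, almost every fibre over $\pi_vE$ has dimension at least $\dim_HE-1$. The reverse inequality holds almost everywhere by \cite[Theorem 7.7]{Ma95}.
\end{proof}

\appendix

\section{Diophantine examples}\label{sec:ex}

Following \cite{JS26b}, a vector $(\beta_1,\ldots,\beta_m)$ satisfies $(D)'_\tau$ if $\max_j\|t\beta_j\|_\T\ge ct^{-\tau}$ for all real $t\ge1$. By \cite[Lemma A.1]{JS26b}, this is equivalent to $(D)_\tau$ for $(\beta_2/\beta_1,\ldots,\beta_m/\beta_1)$. By Perron's theorem \cite[Lemma A.5]{JS26b}, the vector $(2^{j/(m+1)})_{j=1}^m$ satisfies $(D)_{1/m}$.

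\begin{lemma}\label{lem:factor}
If $(\beta_{ij})_j$ satisfies $(D)'_\tau$ for each $i<d$, then $(D)''_\tau$ holds, whatever the last system is.
\end{lemma}

\begin{proof}
If $\sum_it_i=0$ and $|t|\ge1$, then $(d-1)|t_i|\ge|t|$ for some $i<d$. Apply $(D)'_\tau$ at $(d-1)|t_i|$, and use $\|(d-1)x\|_\T\le(d-1)\|x\|_\T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
For (i), we use the sets constructed in \cite[Appendix A.4]{JS26b}. Take $m>1+1/\eps$ and $r_j=\exp(-c2^{(j-1)/m})$ for $1\le j\le m$, where $c$ is determined by $\sum_jr_j^a=1$. Then $\sum_jr_j<1$. Placing intervals of these lengths in $[0,1]$ with equal gaps defines a strongly separated set $K$ of dimension $a$. Its logarithms satisfy $(D)'_{1/(m-1)}$, so Lemma \ref{lem:factor} and Theorem \ref{thm:two} apply.

For (ii), Roth's theorem shows that an algebraic irrational satisfies $(D)_\tau$ for every $\tau>1$. The first two systems therefore satisfy $(D)'_\tau$ for every $\tau>1$. Now apply Lemma \ref{lem:factor} and Theorem \ref{thm:three} with $d=3$.
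\end{proof}

The proof of (ii) applies to any two quotients with irrationality exponent $2$, and so to Lebesgue-almost every pair.

\end{document}
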